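\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\avg}{\mathop{{-}\mkern-17mu\int}\nolimits}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Second derivatives of the stress field]{Optimal second order regularity of the stress field for $p$-Laplace equations, for every $p>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $-\Delta_p u=f$, where $1<p<\infty$ is arbitrary. We prove that the second derivatives of the stress field $|\nabla u|^{p-2}\nabla u$ lie locally in the Hardy space $\mathcal H^1$ exactly when $\nabla f$ does. In particular, the stress field is in $W^{2,1}_{loc}$ if $f\in W^{1,q}_{loc}$ for some $q>1$. Weighted third order estimates follow. The power $p-1$ cannot be lowered and, for $p\ne2$, the summability cannot be raised, even if $f$ is smooth.
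\end{abstract}

\maketitle

\section{Introduction}

This paper is about third order interior regularity for the equation
\begin{equation}\label{eq}
-\Delta_p u:=-\dv(|\nabla u|^{p-2}\nabla u)=f\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge2$, $1<p<\infty$ and $f\in L^1_{loc}(\Omega)$. We write
\[
V:=|\nabla u|^{p-2}\nabla u
\]
for the stress field. A weak solution is a function $u\in W^{1,p}_{loc}(\Omega)$ with $\int V\cdot\nabla\psi=\int f\psi$ for all $\psi\in C_c^\infty(\Omega)$. For bounded $f$ the gradient is H\"older continuous \cite{DB,T}, but smoothness may be lost on the critical set $Z_u:=\{\nabla u=0\}$.

Up to one derivative, $V$ behaves much like the gradient of a solution of Poisson's equation. Cianchi and Maz'ya \cite{CM} showed that $V\in W^{1,2}_{loc}$ if and only if $f\in L^2_{loc}$. Fractional estimates are in \cite{AKM,BDW}, and the limiting case for measure data is in \cite{DKM}. For more regular $f$, Damascelli and Sciunzi \cite{DS} obtained the local integrability of $|V|^{\theta-1}|DV|^2$ for every $\theta>0$; see also \cite{MMS}.

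The next derivative was studied by Baratta, Sciunzi and Vuono \cite{BSV}. They proved that
\begin{equation}\label{power}
|\nabla u|^{k-1}\nabla u\in W^{2,1}_{loc}(\Omega)
\end{equation}
when $p$ is close to $2$, $f\in W^{2,q/(q-1)}_{loc}\cap C^{1,\beta'}_{loc}$, and $k$ exceeds a threshold that depends on $p$, on $q$ and on whether $f$ has a strict sign. Their exponents always satisfy $k>\max\{1,p-1\}$, so $V$ itself is not covered. Further results for $p$ close to $2$ are in \cite{IV,ISV}. Nguyen and Truong \cite{NT} obtain classical derivatives for homogeneous functions of $\nabla u$ of sufficiently high degree. For $f=0$, higher derivatives of $V$ are treated in \cite{MSTU} in the plane, and second derivatives of $V$ by Kim \cite{K}, also for systems.

We prove \eqref{power} for all $p>1$ and all $k\ge p-1$, with no sign condition. For $k=p-1$ we obtain an equivalence like that of \cite{CM}, one order higher. As always with $L^1$ estimates, the equivalence takes place in the Hardy space $\mathcal H^1$, which we use through a pointwise description. A function $g\ge0$ is a \emph{Haj\l asz gradient} of $F$ on an open set $U$ if
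\[
|F(x)-F(z)|\le|x-z|\,(g(x)+g(z))\quad\text{for all $x,z\in U$ outside a null set.}
\]
We write $F\in M^{1,1}_{loc}(\Omega)$ if $F$ has an integrable Haj\l asz gradient near each point. By \cite{KS}, this means that $\nabla(\zeta F)\in\mathcal H^1(\R^n)$ for all $\zeta\in C^\infty_c(\Omega)$. It holds if $\nabla F$ is locally in $L\log L$, and so if $F\in W^{1,q}_{loc}$ with $q>1$. For a ball $B$ of radius $r$ we set
\[
\omega(F,B):=\frac1r\avg_B|F-F_B|,\qquad N_UF(x):=\sup_{x\in B\subset U}\omega(F,B),
\]
where $F_B$ is the mean of $F$ on $B$. Thus $N_U$ is Calder\'on's maximal operator \cite{Cal}.

\begin{thm}\label{main}
Let $1<p<\infty$, let $u$ be a weak solution of \eqref{eq}, and let $B$ be a ball of radius $r$ with $10B\Subset\Omega$.

\noindent{\rm(a)} We have $f\in M^{1,1}_{loc}(\Omega)$ if and only if $V\in W^{1,1}_{loc}(\Omega)$ and $DV\in M^{1,1}_{loc}(\Omega)$. In this case
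\[
|\nabla u|^{p-2}\nabla u\in W^{2,1}_{loc}(\Omega,\R^n),
\]
and for every Haj\l asz gradient $g$ of $f$ on $10B$,
\begin{equation}\label{strong}
\int_B\big(|D^2V|+N_B(DV)\big)\le C(n,p)\int_{10B}\big(g+r^{-2}|V|\big).
\end{equation}

\noindent{\rm(b)} If only $f\in BV_{loc}(\Omega)$, then $V\in W^{1,1}_{loc}(\Omega)$ and
\[
\|N_B(DV)\|_{L^{1,\infty}(B)}\le C(n,p)\Big(|Df|(10B)+r^{-2}\int_{10B}|V|\Big).
\]
\end{thm}

Neither $f$ nor $\nabla u$ is assumed to be bounded. If $\Omega=\R^n$ and $r^{-2}\int_{B_r}|V|\to0$ as $r\to\infty$, then \eqref{strong} shows that $\|D^2V\|_{\mathcal H^1}$ and $\|\nabla f\|_{\mathcal H^1}$ are comparable. For higher powers of the gradient, and for the third derivatives of $u$, we deduce the following.

\begin{thm}\label{powers}
Let $1<p<\infty$, $f\in M^{1,1}_{loc}(\Omega)$, and let $u\in C^1(\Omega)$ be a weak solution of \eqref{eq}. Then \eqref{power} holds for every $k\ge p-1$. Moreover, for $k>p-1$ and $\tilde\Omega\Subset\Omega$,
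\begin{equation}\label{third}
\int_{\tilde\Omega\setminus Z_u}|\nabla u|^{k-1}|D^3u|<\infty.
\end{equation}
\end{thm}

Quadratic third order estimates of the kind introduced in \cite{BSV} then follow for every $p$.

\begin{thm}\label{quadratic}
Let $1<p<\infty$, $f\in C^{1,\beta'}_{loc}(\Omega)$ with $\beta'>0$, and let $u\in C^{1,\beta}_{loc}(\Omega)$ solve \eqref{eq}, where $0<\beta\le\min\{1,\frac1{p-1}\}$. If $\gamma\ge1$ and $\alpha>\frac{\gamma+1}\beta-\gamma$, then for $\tilde\Omega\Subset\Omega$,
\begin{equation}\label{quad}
\int_{\tilde\Omega\setminus Z_u}|\nabla u|^{p-2+\alpha}|D^2u|^{\gamma-1}|D^3u|^2<\infty.
\end{equation}
\end{thm}

To test these ranges, consider
\begin{equation}\label{profile}
u=\tfrac{p-1}{p}|x_n|^{p/(p-1)},\qquad V=x_ne_n,\qquad f=-1.
\end{equation}
Here \eqref{power} fails for $0<k<p-1$. If $p\ne2$, then \eqref{third} fails for $k=p-1$, and \eqref{quad} fails for $\alpha=1+(\gamma+1)(p-2)$; both integrands equal $c/|x_n|$. So the ranges in Theorem \ref{powers} are optimal. The range in Theorem \ref{quadratic} is optimal for $p>2$ whenever one may take $\beta=1/(p-1)$. This is the $C^{p'}$ conjecture, which holds in the plane \cite{ATU} and, by recent preprints, for $p$ near $2$ \cite{LL} and for large $p$ \cite{MWZ}. In the remaining cases we do not determine the best $\alpha$.

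The summability in Theorem \ref{main} is also optimal, however close $p$ is to $2$.

\begin{thm}\label{sharp}
Let $p\ne2$, and let $\Theta:[0,\infty)\to[0,\infty)$ be nondecreasing with $\Theta(t)/t\to\infty$ as $t\to\infty$. There are $f\in C^\infty(B_1)$ and a solution $u\in C^1(B_1)$ of \eqref{eq} such that $\int_{B_r}\Theta(|D^2V|)=\infty$ for every $r\in(0,1)$. In particular, $f$ may be smooth while $V\notin W^{2,q}_{loc}$ for all $q>1$.
\end{thm}

The difficulty in Theorem \ref{main} is that differentiating the equations for $V$ produces terms of size $|DV|^2/|V|$, which is not integrable in \eqref{profile}. We only control its angular part $E=|V|\,|D(V/|V|)|^2$. This is a weighted form of the Sternberg--Zumbrun quantity \cite{SZ}, used for the $p$-Laplacian in \cite{FSV}. We show that where $E$ is small compared with $\omega(DV,B)$, the field $V$ is close to a constant or to a copy of \eqref{profile}. The linearization at \eqref{profile} has singular solutions, but a bound on $N(DV)$ in $L^s$, with $s<1$ close to $1$, excludes them. This gives a good-$\lambda$ inequality in which the $L^s$ bound can be absorbed. The use of level set estimates obtained by approximation follows Caffarelli and Peral \cite{CP}, and the argument by contradiction is in the spirit of Simon \cite{Si}.

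Section \ref{prelim} collects the tools and the estimate for $E$. The four theorems are proved in Section \ref{proofs}.

\section{Notation and preliminary results}\label{prelim}

\noindent{\bf Notation.} The ball $B_r$ is centred at the origin, and $tB$ is the concentric dilate of $B$. Matrices carry the Euclidean norm, and $(DV)_{il}=\partial_lV_i$. We denote by $M$ the uncentred Hardy--Littlewood maximal operator and put $M_tg=(M|g|^t)^{1/t}$. For $0<t<1$, $M_t$ is bounded on $L^1$ and on $L^{1,\infty}$. For $\xi\ne0$ and a matrix $X$ we set
\[
a:=\frac{2-p}{p-1}>-1,\quad P(\xi):=\frac{\xi\otimes\xi}{|\xi|^2},\quad S(\xi,X):=(I+aP(\xi))X-X^T(I+aP(\xi)).
\]
Note that $\nabla u=|V|^aV$.

\begin{lem}[see \cite{H1,H2,KS}]\label{haj}
Let $B$ be a ball and $F\in L^1(B)$.
\begin{itemize}
\item[(i)] $C(n)N_BF$ is a Haj\l asz gradient of $F$ on $\frac14B$. If $F\in W^{1,1}(B)$, then $C(n)M(|DF|\1_B)$ is one on $B$. If $F$ has a Haj\l asz gradient $g\in L^1(B)$, then $F\in W^{1,1}(B)$ and $|DF|\le C(n)g$.
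\item[(ii)] If $g$ is a Haj\l asz gradient of $F$ on $B$, then
$\omega(F,\frac12B)\le C(n)\big(\avg_Bg^{n/(n+1)}\big)^{(n+1)/n}$.
\item[(iii)] Let $\frac n{n+1}<t\le1$. A function $F\in L^1(\R^n)$ has $\nabla F\in\mathcal H^t(\R^n)$ if and only if it has a Haj\l asz gradient $g\in L^t(\R^n)$. Moreover, $\|\nabla F\|_{\mathcal H^t}$ is comparable to $\inf\|g\|_{L^t}$.
\end{itemize}
\end{lem}

Part (ii) is \cite[Theorem 8.7]{H1}, and part (iii) is \cite[Theorem 1]{KS}. We fix once and for all $s=s(n,p)\in(\frac n{n+1},1)$ so close to $1$ that
\begin{equation}\label{s}
\vartheta:=n+1-\frac ns>\max\{0,-a\}.
\end{equation}

Let $g$ be a Haj\l asz gradient of $F$ on $B$. For $U\Subset B$ and small $h\in\R^n$,
\begin{equation}\label{transl}
\|F(\cdot+h)-F\|_{L^1(U)}\le C|h|^\vartheta\|g\|_{L^s(B)}.
\end{equation}
To see this, cover $U$ by balls $B^i$ of radius $|h|$ such that the $4B^i\subset B$ have bounded overlap. By (ii), the integral over $B^i$ is at most $C|h|^\vartheta(\int_{4B^i}g^s)^{1/s}$, and we sum using $1/s>1$. Also, directly from the definition, for $\zeta\in C_c^\infty(B)$,
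\begin{equation}\label{product}
(\|\zeta\|_\infty g+\|\nabla\zeta\|_\infty|F|)\1_B\ \text{ is a Haj\l asz gradient of $\zeta F$ on $\R^n$.}
\end{equation}

\begin{lem}\label{CZ}
The operator $\mathcal Aw:=(S(e_n,Dw),\dv w)$ has injective symbol. If $w\in W^{1,1}(\R^n,\R^n)$ has compact support, $g$ is a Haj\l asz gradient of $\mathcal Aw$ on $\R^n$, and $\frac n{n+1}<t\le1$, then
\[
\|N_{\R^n}(Dw)\|_{L^t}\le C(n,p,t)\|g\|_{L^t}.
\]
\end{lem}

\begin{proof}
Suppose that $\xi\ne0$, $S(e_n,\eta\otimes\xi)=0$ and $\eta\cdot\xi=0$. Then $(I+aP(e_n))\eta$ is parallel to $\xi$, hence orthogonal to $\eta$. Since $a>-1$, this gives $\eta=0$.

It follows that $Dw=m(D)\mathcal Aw$, with $m$ homogeneous of degree zero and smooth off the origin. Such multipliers are bounded on $\mathcal H^t$ \cite[Chapter III, \S3]{St}. By Lemma \ref{haj}(iii), $Dw$ has a Haj\l asz gradient $\tilde g$ with $\|\tilde g\|_{L^t}\le C\|g\|_{L^t}$. By Lemma \ref{haj}(ii), $N_{\R^n}(Dw)\le CM_{n/(n+1)}\tilde g$, and the maximal theorem concludes the proof.
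\end{proof}

\begin{thm}[see \cite{DB,T}]\label{C1}
There is $\beta_0=\beta_0(n,p)>0$ such that every solution of \eqref{eq} in $B_{2r}$ with bounded $f$ satisfies
\[
\Big(\sup_{B_r}|\nabla u|+r^{\beta_0}[\nabla u]_{C^{0,\beta_0}(B_r)}\Big)^{p-1}\le C(n,p)\bigg(\Big(\avg_{B_{2r}}|V|^{1/2}\Big)^2+r\sup_{B_{2r}}|f|\bigg).
\]
\end{thm}

This is usually stated with the $L^p$ mean of $\nabla u$; the standard interpolation and iteration over radii lowers the exponent to any positive number.

If $f$ is smooth, then $u$ is smooth off $Z_u$. There we put
\[
\nu:=V/|V|,\qquad E:=|V||D\nu|^2,
\]
and we set $E=0$ on $Z_u$. The next lemma comes from the test function of \cite{DS}, taken at its limiting exponent.

\begin{lem}\label{energy}
Let $u$ solve \eqref{eq} near $\overline{B_2}$, with $f$ smooth. Off $Z_u$ we have
\begin{equation}\label{structure}
S(V,DV)=0,\qquad |DV+fP(V)|^2\le C|V|E.
\end{equation}
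Moreover $V\in W^{1,2}_{loc}$, and for $0<\theta\le1$ and $R>0$,
\begin{equation}\label{en}
\int_{B_1}(E+|DV|)+\frac{\theta}{R^{\theta}}\int_{B_1\cap\{0<|V|<R\}}|V|^{\theta-1}|DV|^2\le C\int_{B_2}(|V|+|\nabla f|),
\end{equation}
where $C=C(n,p)$.
\end{lem}

\begin{proof}
Off $Z_u$, write $P=P(V)$, $Y=|\nabla u|^{p-2}D^2u$ and $A=I+(p-2)P=(I+aP)^{-1}$. Then
\[
DV=AY,\qquad |V|D\nu=(I-P)Y,\qquad \nabla|V|=(p-1)Y\nu.
\]
The symmetry of $Y$ gives $S(V,DV)=0$ and $|Y-PYP|\le2|V||D\nu|$. Hence $DV$ differs from a multiple of $P$ by at most $C|V||D\nu|$. Since $\tr DV=-f$, \eqref{structure} follows. The same formulas give
\[
\tr(DV\,D\nu)=|V|\tr(D\nu\,A\,D\nu^T)\ge cE,\qquad
(DV\nu)\cdot\nabla|V|=\frac{A\nabla|V|\cdot\nabla|V|}{p-1}\ge c\big|\nabla|V|\big|^2.
\]

Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, nondecreasing and zero near $0$. Let $\zeta\in C_c^\infty(B_2)$ equal $1$ on $B_1$. Test $-\dv\partial_iV=\partial_if$ with $\nu_i\chi(|V|)\zeta^2$ and sum over $i$:
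\[
c\int\Big(\chi E+\chi'\big|\nabla|V|\big|^2\Big)\zeta^2\le\int\chi\big(|\nabla f|\zeta^2+2|DV||\zeta||\nabla\zeta|\big).
\]
Since $|DV|\le|f|+C\sqrt{|V|E}$, Young's inequality bounds the left side by $C\int_{B_2}(|V|+|f|+|\nabla f|)$. The term $|f|$ can be dropped, by Poincar\'e's inequality and $\int f\zeta^2=\int V\cdot\nabla\zeta^2$.

Now let $\chi\uparrow1$. Then take $\chi(t)=(\min\{t/R,1\}^\theta-\varepsilon)_+$ and let $\varepsilon\to0$. As $|DV|^2=|\nabla|V||^2+|V|E$, we obtain \eqref{en} with $DV$ extended by zero on $Z_u$. Finally, the fields $(|V|-\varepsilon)_+\nu$ converge uniformly to $V$, and their gradients are bounded by $|DV|$. The case $\theta=1$, applied locally, gives $V\in W^{1,2}_{loc}$, and then $DV=0$ a.e.\ on $Z_u$.
\end{proof}

\section{Main results}\label{proofs}

We call $f$ \emph{regular} if it is smooth and $\nabla f\ne0$ on $\{f=0\}$. We begin with a qualitative bound, which will justify an absorption argument. Its proof uses Schauder estimates at an intrinsic scale, as in \cite{NT}; here the scale is chosen by a maximal function.

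\begin{lem}\label{apriori}
Let $u$ solve \eqref{eq} near $\overline{B_2}$, with $f$ regular. Then $N_{B_1}(DV)\in L^\sigma(B_1)$ for every $\sigma\in(0,1)$.
\end{lem}

\begin{proof}
Since $f=-\tr DV=0$ a.e.\ on $Z_u$, we have $|Z_u|=0$. Put $h=|DV||V|^{-1/2}\1_{B_2}$. By Lemma \ref{energy} and a covering, $|V|^\theta h^2\in L^1(B_2)$ for all $\theta>0$. In particular $f^2|V|^{-1/2}\in L^1(B_2)$. As $f$ is regular, $|f|^{-1/2}\in L^1(B_2)$. By H\"older's inequality,
\[
|V|^{-1/10}=\big(f^2|V|^{-1/2}\big)^{1/5}\big(|f|^{-1/2}\big)^{4/5}\in L^1(B_2).
\]
A second use of H\"older's inequality, with $\theta$ small, gives $h\in L^t$ for every $t<2$.

Fix $x\in B_1\setminus Z_u$ and set
\[
\mu:=Mh(x)^2+\|f\|_{C^2(B_2)}+4\sup_{B_2}|V|,\qquad \rho:=(|V(x)|/\mu)^{1/2}\le\tfrac12.
\]
By the maximal theorem, it suffices to prove that $N_{B_1}(DV)(x)\le C\mu$.

We have $|\nabla|V|^{1/2}|\le h$. Poincar\'e's inequality on dyadic balls gives $\avg_{B_r(x)}|V|^{1/2}\le|V(x)|^{1/2}+Cr\mu^{1/2}$ for $r\le1$. Also $|f(x)|\le Ch(x)|V(x)|^{1/2}\le C\mu\rho$, so $\sup_{B_r(x)}|f|\le C\mu(\rho+r)$. Theorem \ref{C1} yields
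\begin{equation}\label{growth}
\sup_{B_r(x)\cap B_2}|V|\le C\mu(\rho^2+r^2)
\end{equation}
for $r\le\frac12$. For $r>\frac12$ this bound is trivial.

The function $\tilde u(z)=u(x+\rho z)/(\rho|\nabla u(x)|)$ satisfies $|\nabla\tilde u(0)|=1$ and $|\nabla\tilde u|\le C$ in $B_1$. Its source $\rho f(x+\rho z)/|V(x)|$ is bounded by $C$ in $C^2(B_1)$. By Theorem \ref{C1}, $|\nabla\tilde u|\ge\frac12$ on a ball of fixed radius. Schauder estimates then give $|D^2V|\le C\mu$ on $B_{2c\rho}(x)$, for some $c=c(n,p)>0$.

Let $x\in B\subset B_1$, where $B$ has radius $r$. If $r\le c\rho$, the last bound gives $\omega(DV,B)\le C\mu$. If $r>c\rho$, then by \eqref{growth},
\[
\omega(DV,B)\le\frac2r\,\sup_B|V|^{1/2}\avg_Bh\le C\mu.\qedhere
\]
\end{proof}

Next we study the linearization at \eqref{profile}. In this lemma we write $x=(x',y)$ and $w=(w',w_n)$.

\begin{lem}\label{linear}
Let $a\ne0$ and $w\in W^{1,1}(B_4,\R^n)$. Assume that $\dv w$ is constant, that
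\begin{equation}\label{lin}
y\,\partial_yw'+aw'-(1+a)\,y\,\nabla'w_n\quad\text{is an affine map,}
\end{equation}
and that $\|Dw(\cdot+h)-Dw\|_{L^1(U)}=O(|h|^\vartheta)$ as $h\to0$, for each $U\Subset B_4$. Then
\[
\|D^2w\|_{L^\infty(B_1)}\le C(n,p)\|w\|_{W^{1,1}(B_4)}.
\]
\end{lem}

\begin{proof}
Since $a\ne0,-1$, the operator $y\partial_y+a$ is bijective on affine functions. After subtracting from $w$ an affine map of size at most $C\|w\|_{W^{1,1}}$, we may assume that the expression in \eqref{lin} vanishes and that $\dv w=0$. These equations and the translation bound are preserved by mollification in $x'$. So we may also assume that $w$ and all its $x'$-derivatives are continuous on $\overline{B_3}$.

Put $\phi=w_n$. Solving the differential equation in $y$, we find for $\pm y>0$ that
\[
w'=J+c^\pm(x')|y|^{-a},\qquad J:=(1+a)\,y\int_0^1t^a\,\nabla'\phi(x',ty)\,dt.
\]
We claim that $c^\pm=0$. For $a>0$ this follows from the continuity of $w$. Let $-1<a<0$. The function $\partial_yJ=(1+a)\nabla'\phi-aJ/y$ is bounded. If $c^+\not\equiv0$, then for small $h>0$,
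\[
\int_{B_3\cap\{0<y<h\}}|\partial_yw'(x',y+h)-\partial_yw'(x',y)|\ge ch^{-a}-Ch,\qquad c>0.
\]
This contradicts $\vartheta>-a$. The same argument applies to $c^-$. Therefore
\begin{equation}\label{volterra}
w'=(1+a)\,y\int_0^1t^a\,\nabla'\phi(x',ty)\,dt,\qquad\partial_y\phi=-\dv'w'.
\end{equation}
By induction on the number of $y$-derivatives, $w$ is smooth in $B_3$. Moreover, on balls centred on $\{y=0\}$, every derivative of $w$ is bounded in terms of $\phi$ and its $x'$-derivatives. We also get $\partial_y\phi=0$ on $\{y=0\}$, and
\[
\mathcal L\phi:=\partial_y^2\phi+\frac ay\,\partial_y\phi+(1+a)\Delta'\phi=0.
\]

If $\psi$ is smooth and $\partial_y\psi=0$ on $\{y=0\}$, then $\mathcal L\psi$ extends continuously to this hyperplane, with value $(1+a)\Delta\psi$. Thus $\mathcal L\psi\le0$ at interior maxima. Since $\mathcal L|x|^2>0$, the weak maximum principle holds for such $\psi$.

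We now use Bernstein's method. For a radial cutoff $\zeta$ and large $C$, we have $\mathcal L(\zeta^2|\nabla'\phi|^2+C\phi^2)\ge0$. By scaling, $\sup_{\frac12B}|\nabla'\phi|\le Cr^{-1}\sup_B|\phi|$ for balls $B\subset B_3$ of radius $r$ centred on $\{y=0\}$. The same applies to the $x'$-derivatives of $\phi$. Together with \eqref{volterra}, this gives
\[
\sup_{B_1}|D^2w|\le C\sup_{B_2}|\phi|,\qquad \sup_{\frac12B}|\nabla\phi|\le\frac Cr\sup_B|\phi|.
\]
Combining the second bound with the classical gradient estimate away from $\{y=0\}$, we get $|\nabla\phi(x)|\le Cr^{-1}\sup_{B_r(x)}|\phi|$ for every $B_r(x)\subset B_3$. With $d=3-|x|$ and $0<\theta<\frac14$, it follows that
\[
|\phi(x)|\le\avg_{B_{\theta d}(x)}|\phi|+C\theta\sup_{B_{d/2}(x)}|\phi|.
\]
Multiply by $d^n$, take the supremum over $B_3$, and choose $\theta$ small. This gives $\sup_{B_2}|\phi|\le C\|\phi\|_{L^1(B_3)}$, and the lemma follows.
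\end{proof}

The following proposition is the core of the proof. It is essential that $K$ does not depend on $\Lambda$.

\begin{prop}\label{key}
There is $K=K(n,p)\ge1$ with the following property. For all $\varepsilon,\Lambda>0$ there is $\delta=\delta(n,p,\varepsilon,\Lambda)>0$ such that, if $u$ solves \eqref{eq} near $\overline{B_{12}}$ with $f$ smooth, $g$ and $g^*$ are Haj\l asz gradients of $f$ and $DV$ on $B_{12}$, and
\begin{gather*}
\omega(DV,B_{12})\le1\le\omega(DV,B_1),\qquad\Big(\avg_{B_{12}}(g^*)^s\Big)^{1/s}\le\Lambda,\\
\Big(\avg_{B_{12}}E^{1/2}\Big)^2+\Big(\avg_{B_{12}}g^s\Big)^{1/s}\le\delta,
\end{gather*}
then $|\{x\in B_5:N_{B_5}(DV)(x)>K\}|\le\varepsilon$.
\end{prop}

\begin{proof}
Fix $\Lambda$, and take a sequence $V_j,f_j,E_j,g_j,g_j^*$ that satisfies the hypotheses with $\delta_j\to0$. It suffices to show that $|\{N_{B_5}(DV_j)>K\}|\to0$ along a subsequence, with $K$ depending only on $n$ and $p$. We pass to subsequences without comment.

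\smallskip
\noindent\textbf{Step 1: the limiting profile.}
Write $V_j=L_j+w_j$, where $L_j$ is affine and $w_j$, $Dw_j$ have mean zero on $B_{12}$. Then $\|w_j\|_{W^{1,1}(B_{12})}\le C(n)$. By \eqref{transl} and the Kolmogorov--Riesz theorem, $w_j\to w$ in $W^{1,1}_{loc}(B_{12})$. We may assume that $(w_j,Dw_j,E_j)\to(w,Dw,0)$ a.e.

The limit satisfies $\|w\|_{W^{1,1}(B_{12})}\le C(n)$ and the translation bound of Lemma \ref{linear}. Its divergence is constant, by \eqref{transl} applied to $f_j$. It is not affine, because $\omega(Dw,B_1)\ge1$.

Let $m_j=1+\sup_{B_{12}}|L_j|$. We may assume that $L_j/m_j\to L$ and $1/m_j\to\kappa\ge0$. Then $V_j/m_j\to W:=L+\kappa w$, and $c:=\dv W$ is constant. Dividing the inequality in \eqref{structure} by $m_j^2$, we obtain
\[
DW=cP(W)\quad\text{a.e.\ on }\{W\ne0\},
\]
while $DW=0$ a.e.\ on $\{W=0\}$. If $c=0$, then $W$ is constant.

If $c\ne0$, then $W$ is Lipschitz and $\nabla|W|^2=2cW$. Hence $\Delta|W|^2=2c^2$, and so $W$ is real analytic. On a ball where $W\ne0$ we have $D(W/|W|)=(I-P(W))DW/|W|=0$. Therefore $W=c(x\cdot e+b)e$ for a unit vector $e$ and some $b\in\R$, first on that ball and then everywhere.

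In both cases $W$ is affine. Since $w$ is not, $\kappa=0$. Thus $m_j\to\infty$ and $L=W\not\equiv0$. After a rotation,
\[
L=e_n\qquad\text{or}\qquad L=c\,y\,e_n,\quad\text{where }y:=x_n+b,\ c\ne0.
\]

\smallskip
\noindent\textbf{Step 2: the linearized system.}
Let $\mathcal O=B_{12}\cap\{L\ne0\}$, and define
\[
\Phi_j(x,\eta,X):=S(L_j(x)+\eta,\,DL_j+X),\qquad T_j(x):=S(L_j(x),DL_j).
\]
The map $S$ is $0$-homogeneous in its first argument and linear in the second. With $\tilde L_j=L_j/m_j$, this gives
\[
\Phi_j-T_j=S\Big(\tilde L_j+\frac\eta{m_j},X\Big)+\int_0^1D_\xi S\Big(\tilde L_j+\frac{t\eta}{m_j},D\tilde L_j\Big)\eta\,dt.
\]
The right side converges to $S(e_n,X)+\mathcal B(x)\eta$ in $C^1$ on compact subsets of $\mathcal O\times\R^n\times\R^{n\times n}$. Here $\mathcal B=0$ if $L=e_n$. Otherwise, with $\eta'=\eta-\eta_ne_n$,
\[
\mathcal B(x)\eta=\frac ay\,(\eta'\otimes e_n-e_n\otimes\eta').
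\]

By \eqref{structure}, $\Phi_j(x,w_j,Dw_j)=0$ wherever $V_j\ne0$. Hence $T_j$ converges a.e.\ in $\mathcal O$. Now $|\tilde L_j|^2T_j$ is a matrix of polynomials of degree at most two, so its coefficients converge. Therefore $T_j\to T=Q/|L|^2$ in $C^1_{loc}(\mathcal O)$, where $Q$ has degree at most two. We conclude that $\Phi_j\to\Phi:=S(e_n,X)+\mathcal B\eta+T$ in $C^1$ on compact sets, and that
\begin{equation}\label{limit}
S(e_n,Dw)+\mathcal Bw+T=0\quad\text{a.e.\ in }B_{12},\qquad\dv w=\text{const}.
\end{equation}
This system is elliptic by Lemma \ref{CZ}, so $w$ is smooth in $\mathcal O$.

\smallskip
\noindent\textbf{Step 3: $\|D^2w\|_{L^\infty(B_5)}\le C(n,p)$.}
Suppose first that $L=e_n$ or $a=0$. Then $\mathcal B=0$, and $T$ is a polynomial of degree at most two whose $L^1$ norm is bounded by \eqref{limit}. The claim follows from interior estimates for $\mathcal A$.

Otherwise, let $x_0\in B_5$. Suppose that $|y(x_0)|\ge1$. On $B_{1/2}(x_0)$ the functions $\mathcal B$ and $y(x_0)/y$ are uniformly bounded with all derivatives, and $y(x_0)/y\ge\frac23$. As $T$ is a quadratic polynomial times $(y(x_0)/y)^2$, its derivatives on this ball are controlled by its $L^1$ norm, which is bounded by \eqref{limit}. Interior estimates apply again.

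If $|y(x_0)|<1$, let $z$ be the projection of $x_0$ on $\{y=0\}$, so that $B_4(z)\subset B_{10}$. The entries $(i,n)$, $i<n$, of \eqref{limit} read
\[
y\,\partial_yw_i+aw_i-(1+a)\,y\,\partial_iw_n=-\frac{Q_{in}}{c^2y}.
\]
The left side is integrable on $B_4(z)$. Hence $Q_{in}$ vanishes on $\{y=0\}$, and the right side is affine. Lemma \ref{linear} now bounds $D^2w$ on $B_1(z)$, which contains $x_0$.

This proves the claim. By Poincar\'e's inequality we can fix $K=K(n,p)$ such that $N_{B_5}(Dw)\le K-1$.

\smallskip
\noindent\textbf{Step 4: the error.}
Let $v_j=w_j-w$. Since $N_{B_5}(DV_j)\le K-1+N_{B_5}(Dv_j)$, it remains to show that $N_{B_5}(Dv_j)\to0$ in measure. As $B_5\setminus\mathcal O$ is null, it is enough to prove this on $B\cap B_5$ for each ball $B$ with $4B\Subset\mathcal O$. In this step constants may depend on $B$ and on the limits, but not on $j$. Fix $t\in(\frac n{n+1},s)$ and put
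\[
R_j:=S(e_n,Dv_j)+\mathcal Bv_j=\Phi(x,w_j,Dw_j).
\]

We use a variant of Lipschitz truncation \cite{AF}. For $C$ large, the function
\[
\gamma_j:=C\big(1+g_j^*+|w_j|+M(|Dw_j|\1_{4B})\big)
\]
dominates $|w_j|+|Dw_j|$ and is a Haj\l asz gradient on $4B$ of each of $w_j$, $Dw_j$ and $R_j$. By the weak $(1,1)$ inequality, $\gamma_j$ is bounded in $L^s(4B)$.

Fix $\Gamma>1$. On $\{\gamma_j\le\Gamma\}$, up to a null set, $w_j$ and $Dw_j$ are bounded by $\Gamma$ and $2\Gamma$-Lipschitz. For large $j$ we have $V_j\ne0$ there, and so $R_j=(\Phi-\Phi_j)(x,w_j,Dw_j)$. By Step 2, the Lipschitz constant $\ell_j$ of $R_j$ on this set tends to zero. It follows that
\[
\ell_j+2\gamma_j\1_{\{\gamma_j>\Gamma\}}
\]
is a Haj\l asz gradient of $R_j$ on $4B$. Indeed, if $\gamma_j(z)\le\Gamma<\gamma_j(x)$, then $\gamma_j(x)+\gamma_j(z)\le2\gamma_j(x)$, and the other cases are clear. Moreover $\int_{\{\gamma_j>\Gamma\}}\gamma_j^t\le C\Gamma^{t-s}$. Letting $\Gamma\to\infty$ slowly with $j$, we find Haj\l asz gradients of $R_j$ that tend to zero in $L^t(4B)$.

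The same is true of $\dv v_j$, for which we use $g_j$, and of $v_j$, for which we use $CM(|Dv_j|\1_{4B})$. In addition, $R_j$, $\dv v_j$ and $v_j$ tend to zero in $L^1(4B)$.

Take $\zeta\in C_c^\infty(4B)$ with $\zeta=1$ on $2B$. Then $\mathcal A(\zeta v_j)$ is a linear combination of $R_j$, $\dv v_j$ and $v_j$ with fixed coefficients in $C^\infty_c(4B)$. By \eqref{product} and Lemma \ref{CZ}, $N_{\R^n}(D(\zeta v_j))\to0$ in $L^t$. A ball that meets $B$ and is not contained in $2B$ has radius bounded from below. Hence, on $B\cap B_5$,
\[
N_{B_5}(Dv_j)\le N_{\R^n}(D(\zeta v_j))+C\|Dv_j\|_{L^1(B_5)},
\]
and the right side tends to zero in measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $DV\in M^{1,1}_{loc}$, then $f=-\tr DV\in M^{1,1}_{loc}$. It remains to prove the estimates. By scaling we take $B=B_{1/4}$. In the first two steps we assume that $u$ solves \eqref{eq} near $\overline{B_2}$ with $f$ regular, and that $g$ is any Haj\l asz gradient of $f$ on $B_1$.

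\smallskip
\noindent\textbf{Step 1: a good-$\lambda$ inequality.}
For a ball $B'=B_\rho(z)$ put $d(B')=1-|z|$, and call $B'$ admissible if $\rho\le d(B')/2$. Set
\[
\varpi(B'):=d(B')^{n+1}\omega(DV,B'),\qquad G(x):=\sup\{\varpi(B'):B'\ni x\text{ admissible}\},
\]
with $G=0$ outside $B_1$. By Lemma \ref{apriori}, $G\in L^\sigma$ for all $\sigma<1$. Set also
\[
H:=M_{1/2}(E\1_{B_1})+M_s(g\1_{B_1}),\qquad\lambda_0:=C_0\|DV\|_{L^1(B_1)},
\]
and let $\lambda>\lambda_0$. If $C_0=C_0(n)$ is large, every admissible ball with $\varpi(B')>\lambda$ has radius at most $d(B')/200$. Dilating such a ball repeatedly by the factor $12$, we reach one with $\varpi(12B')\le\lambda<\varpi(B')$. By Vitali's lemma there are disjoint balls $B^i=B_{r_i}(z_i)$ with this property, such that every admissible ball with $\varpi>\lambda$ lies in some $5B^i$.

Write $d_i=d(B^i)$ and $\lambda_i=\lambda d_i^{-n-1}\ge\lambda$. Every ball $B'\subset48B^i$ is admissible, with $d_i/2\le d(B')\le2d_i$. This has two consequences. First, by Lemma \ref{haj}(i), $C_1d_i^{-n-1}G$ is a Haj\l asz gradient of $DV$ on $12B^i$, with $C_1=C_1(n)$. Second, with $K_1=2^{n+1}K$,
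\[
\{G>K_1\lambda\}\subset\bigcup_i A_i,\qquad A_i:=\{x\in5B^i:N_{5B^i}(DV)(x)>K\lambda_i\}.
\]

Given $\varepsilon>0$ and $\Lambda>1$, let $\delta$ be the constant of Proposition \ref{key} for $\varepsilon$ and $C_1\Lambda$. Suppose that $B^i$ contains a point where $M_sG\le\Lambda\lambda$ and $H\le\delta\lambda$. The field $V(z_i+r_ix)/(\lambda_ir_i^2)$ is the stress field of a rescaled solution. This rescaling divides $\omega(DV,\cdot)$, $E$ and the Haj\l asz gradients of $f$ and $DV$ by $\lambda_i$. So the proposition applies, and $|A_i|\le\varepsilon r_i^n$.

If there is no such point, then $B^i\subset\{M_sG>\Lambda\lambda\}\cup\{H>\delta\lambda\}$, and we use $|A_i|\le5^n|B^i|$. Since the $B^i$ are disjoint subsets of $\{G>\lambda\}$, we obtain for all $\lambda>\lambda_0$
\begin{equation}\label{good}
|\{G>K_1\lambda\}|\le C\varepsilon|\{G>\lambda\}|+5^n|\{M_sG>\Lambda\lambda\}|+5^n|\{H>\delta\lambda\}|.
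\end{equation}

\smallskip
\noindent\textbf{Step 2: absorption.}
Let $\sigma=(1+s)/2$, $R>0$ and $\Psi(t)=\min\{t,R^{1-\sigma}t^\sigma\}$. Then $\int\Psi(G)<\infty$. The function $\Psi(t)/t$ is nonincreasing and $\Psi(t)/t^\sigma$ is nondecreasing. We have
\[
|\{M_sG>\lambda\}|\le\frac C{\lambda^{s}}\int_{\{G>\lambda/2\}}G^s,\qquad\int_0^{2t}\Psi'(\lambda)\lambda^{-s}\,d\lambda\le C\Psi(t)t^{-s},
\]
the latter because $\sigma>s$. Hence $\int\Psi(M_sG)\le C\int\Psi(G)$, with $C$ independent of $R$. Integrating \eqref{good} against $\Psi'(\lambda)\,d\lambda$ gives
\[
\frac1{K_1}\int\Psi(G)\le\lambda_0|B_1|+C(\varepsilon+\Lambda^{-\sigma})\int\Psi(G)+\frac{5^n}\delta\int H.
\]
Choose $\varepsilon$ and $\Lambda$, depending only on $n$ and $p$, so that the middle term can be absorbed. Then let $R\to\infty$. Since $\int H\le C\int_{B_1}(E+g)$, \eqref{en} yields
\begin{equation}\label{G1}
\|G\|_{L^1}\le C\int_{B_2}(|V|+|\nabla f|)+C\int_{B_1}g.
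\end{equation}

As $f$ is smooth, we may take $g$ bounded, and so $\|G\|_{L^{1,\infty}}<\infty$. Now take $g=CM(|\nabla f|\1_{B_1})$, multiply \eqref{good} by $\lambda$, and take suprema. Using the boundedness of $M_s$ on $L^{1,\infty}$, the same absorption gives
\begin{equation}\label{Gweak}
\|G\|_{L^{1,\infty}}\le C\int_{B_2}(|V|+|\nabla f|).
\end{equation}

\smallskip
\noindent\textbf{Step 3: approximation.}
Let $u$ and $f$ be as in the theorem, with $B_{5/2}\Subset\Omega$. Let $\varphi_j$ be standard mollifiers. By Sard's theorem there are $c_j\to0$ such that $f_j=f*\varphi_j+c_j$ is regular in $B_{9/4}$. We have $f_j=-\dv F_j$, where $F_j=V*\varphi_j-c_jx/n\to V$ in $L^{p/(p-1)}(B_{9/4})$.

Let $u_j\in u+W_0^{1,p}(B_{9/4})$ solve $-\Delta_pu_j=f_j$, and let $V_j$ be its stress field. Then
\[
\int_{B_{9/4}}(V_j-V)\cdot\nabla(u_j-u)=\int_{B_{9/4}}(F_j-V)\cdot\nabla(u_j-u).
\]
The usual monotonicity inequalities give $\nabla u_j\to\nabla u$ in $L^p$, hence $V_j\to V$ in $L^1$.

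In case (a) we may assume that $g\in L^1(B_{5/2})$. Then $g*\varphi_j$ is a Haj\l asz gradient of $f_j$, and $|\nabla f_j|\le Cg*\varphi_j$. In case (b), $\int_{B_2}|\nabla f_j|\le|Df|(B_{5/2})$. So the functions $G_j$ associated with $u_j$ satisfy \eqref{G1} or \eqref{Gweak} with bounded right sides. In particular they are bounded in $L^s(B_1)$.

By \eqref{en}, Lemma \ref{haj}(i) and \eqref{transl}, the sequence $DV_j$ is precompact in $L^1_{loc}(B_1)$. Thus $V_j\to V$ in $W^{1,1}_{loc}(B_1)$. All balls in $B_{1/4}$ are admissible, so
\[
N_{B_{1/4}}(DV)\le\liminf_jN_{B_{1/4}}(DV_j)\le C\liminf_jG_j.
\]
Fatou's lemma gives both bounds for $N_B(DV)$. In case (a), Lemma \ref{haj}(i) then shows that $DV\in M^{1,1}_{loc}\subset W^{1,1}_{loc}$ and $|D^2V|\le CN_B(DV)$ a.e.\ in $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{powers}]
The case $k=p-1$ is Theorem \ref{main}. Let $\kappa=k/(p-1)>1$ and $\theta=\min\{\kappa-1,1\}$. Apply \eqref{en} to the approximations $V_j$ above and use Fatou's lemma. Since $V$ is locally bounded, we get $V\in W^{1,2}_{loc}$ and
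\[
h:=|D^2V|+|V|^{\theta-1}|DV|^2\1_{\Omega\setminus Z_u}\in L^1_{loc}(\Omega).
\]
Recall that $DV=0$ a.e.\ on $Z_u$. By the chain rule, the second derivatives of $(\varepsilon+|V|^2)^{(\kappa-1)/2}V$ are locally bounded by $Ch$, uniformly in $\varepsilon\in(0,1)$, and they converge a.e.\ as $\varepsilon\to0$. By dominated convergence, $|\nabla u|^{k-1}\nabla u=|V|^{\kappa-1}V\in W^{2,1}_{loc}$.

Differentiating $\nabla u=|V|^aV$ twice off $Z_u$, we find on $\tilde\Omega\setminus Z_u$ that
\[
|\nabla u|^{k-1}|D^3u|\le C|V|^{\kappa-1}\big(|D^2V|+|DV|^2/|V|\big)\le Ch.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{quadratic}]
We use the rescaling of \cite{NT}. Let $x\in\tilde\Omega\setminus Z_u$ and $\rho=c|\nabla u(x)|^{1/\beta}$, with $c>0$ small and independent of $x$. The gradient of $u(x+\rho z)/(\rho|\nabla u(x)|)$ is bounded in $C^{0,\beta}(B_1)$ and has modulus at least $\frac12$. The source $\rho f(x+\rho z)/|\nabla u(x)|^{p-1}$ is bounded in $C^{1,\beta'}(B_1)$, because $1/\beta\ge p-1$. Schauder estimates give
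\[
|D^2u(x)|\le C|\nabla u(x)|^{1-1/\beta},\qquad|D^3u(x)|\le C|\nabla u(x)|^{1-2/\beta}.
\]
So the integrand in \eqref{quad} is at most $C|\nabla u|^{k-1}|D^3u|$, where $k=p-1+\alpha+\gamma-(\gamma+1)/\beta>p-1$. We conclude by \eqref{third}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Write $y=x_n$. Choose an odd $\psi\in C_c^\infty(-1,1)$ with $\psi(y)=y$ for $|y|\le\frac12$, and an even $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi=1$ for $|y|\le\frac14$. Define $h_\varepsilon\in C_c^1(-1,1)$ by
\[
\big(\varepsilon^2\chi^2+(h_\varepsilon')^2\big)^{\frac{p-2}2}h_\varepsilon'=\psi.
\]
This equation determines a continuous odd function $h_\varepsilon'$, so $h_\varepsilon$ can indeed be taken with compact support. Let $u_\varepsilon=\varepsilon\chi(y)x_1+h_\varepsilon(y)$, and let $V_\varepsilon$ be its stress field.

Off the support of $\chi'$ we have $\dv V_\varepsilon=\psi'$. Near that support, $h_\varepsilon'$ is smooth in $(\varepsilon,y)$ and stays away from zero. Hence, for all $m$ and $R$, the function $\dv V_\varepsilon$ is smooth on $\{|x_1|\le R\}$ for small $\varepsilon$, and it converges there to $\psi'$ in $C^m$ as $\varepsilon\to0$.

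For $|y|\le\frac14$, with $\delta=\varepsilon^{p-1}$,
\[
V_\varepsilon=\delta F(y/\delta)\,e_1+y\,e_n,
\]
where the smooth function $F$ is defined by $F\big((1+t^2)^{\frac{p-2}2}t\big)=(1+t^2)^{\frac{p-2}2}$. Since $F''(0)=p-2\ne0$, there is $c>0$ such that
\begin{equation}\label{layer}
|D^2V_\varepsilon|\ge c/\delta\quad\text{for }|y|\le c\delta.
\end{equation}

Let $z_j=2^{-j}e_n$, $r_j=2^{-j-2}$ and $b_j=2^{-j^2}$, and put
\[
u(x)=\sum_{j\ge1}b_j^{1/(p-1)}r_j\,u_{\varepsilon_j}\Big(\frac{x-z_j}{r_j}\Big).
\]
The terms are supported in disjoint strips. Choose $\varepsilon_j\le r_j$ so small that $\dv V_{\varepsilon_j}$ is smooth on $\{|x_1|\le1/r_j\}$ and within distance $1$ of $\psi'$ in $C^j$ there. Then the series converges in $C^1(B_1)$, and $u$ solves \eqref{eq} with
\[
f=-\sum_{j\ge1}\frac{b_j}{r_j}\,(\dv V_{\varepsilon_j})\Big(\frac{x-z_j}{r_j}\Big)\in C^\infty(B_1).
\]
By \eqref{layer}, with $\delta_j=\varepsilon_j^{p-1}$,
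\[
\int_{B_{r_j}(z_j)}\Theta(|D^2V|)\ge c\,r_j^n\,\delta_j\,\Theta\Big(\frac{c\,b_j}{r_j^2\,\delta_j}\Big).
\]
For fixed $j$ the right side tends to infinity as $\varepsilon_j\to0$, so we may also require it to be at least $1$. The balls $B_{r_j}(z_j)$ are disjoint and shrink to the origin, which proves the first assertion. The second follows by taking $\Theta(t)=t\log(1+t)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi, N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984), 125--145.

\bibitem{ATU} D. J. Ara\'ujo, E. V. Teixeira, J. M. Urbano, \emph{A proof of the $C^{p'}$-regularity conjecture in the plane}, Adv. Math. 316 (2017), 541--553.

\bibitem{AKM} B. Avelin, T. Kuusi, G. Mingione, \emph{Nonlinear Calder\'on--Zygmund theory in the limiting case}, Arch. Ration. Mech. Anal. 227 (2018), 663--714.

\bibitem{BDW} A. Kh. Balci, L. Diening, M. Weimar, \emph{Higher order Calder\'on--Zygmund estimates for the $p$-Laplace equation}, J. Differential Equations 268 (2020), 590--635.

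\bibitem{BSV} D. Baratta, B. Sciunzi, D. Vuono, \emph{Third order estimates and the regularity of the stress field for solutions to $p$-Laplace equations}, arXiv:2402.17566.

\bibitem{CP} L. A. Caffarelli, I. Peral, \emph{On $W^{1,p}$ estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. 51 (1998), 1--21.

\bibitem{Cal} A. P. Calder\'on, \emph{Estimates for singular integral operators in terms of maximal functions}, Studia Math. 44 (1972), 563--582.

\bibitem{CM} A. Cianchi, V. Maz'ya, \emph{Second-order two-sided estimates in nonlinear elliptic problems}, Arch. Ration. Mech. Anal. 229 (2018), 569--599.

\bibitem{DS} L. Damascelli, B. Sciunzi, \emph{Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations}, J. Differential Equations 206 (2004), 483--515.

\bibitem{DKM} C. De Filippis, T. Kuusi, G. Mingione, \emph{Nonlinear Calder\'on--Zygmund theorems}, arXiv:2612.00590.

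\bibitem{DB} E. DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. 7 (1983), 827--850.

\bibitem{FSV} A. Farina, B. Sciunzi, E. Valdinoci, \emph{Bernstein and De Giorgi type problems: new results via a geometric approach}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008), 741--791.

\bibitem{H1} P. Haj\l asz, \emph{Sobolev spaces on metric-measure spaces}, Contemp. Math. 338 (2003), 173--218.

\bibitem{H2} P. Haj\l asz, \emph{A new characterization of the Sobolev space}, Studia Math. 159 (2003), 263--275.

\bibitem{ISV} F. Iandoli, G. Spadaro, D. Vuono, \emph{Local bounds for nonlinear higher-order vector fields for the $p$-Laplace equation}, arXiv:2602.01926.

\bibitem{IV} F. Iandoli, D. Vuono, \emph{Local behaviour of the second order derivatives of solutions to $p$-Laplace equations}, arXiv:2502.06273.

\bibitem{K} S. Kim, \emph{Sharp source thresholds and higher-order Sobolev regularity for degenerate elliptic equations}, arXiv:2612.09698.

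\bibitem{KS} P. Koskela, E. Saksman, \emph{Pointwise characterizations of Hardy--Sobolev functions}, Math. Res. Lett. 15 (2008), 727--744.

\bibitem{LL} S.-C. Lee, T. Lee, \emph{The $C^{p'}$-regularity conjecture near $p=2$}, arXiv:2609.09966.

\bibitem{MWZ} D. Ma, P. Wang, H. Zhu, \emph{The $C^{p'}$-regularity conjecture at large exponents}, arXiv:2612.05326.

\bibitem{MSTU} J. J. Manfredi, A. Sobral, E. V. Teixeira, J. M. Urbano, \emph{Higher-order estimates for $p$-harmonic functions in the plane}, arXiv:2611.24842.

\bibitem{MMS} L. Montoro, L. Muglia, B. Sciunzi, \emph{Optimal second order boundary regularity for solutions to $p$-Laplace equations}, arXiv:2305.08447.

\bibitem{NT} Q. H. Nguyen, L. X. Truong, \emph{Higher regularity of homogeneous gradient compositions for $p$-Laplace-type equations}, arXiv:2608.11586.

\bibitem{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997), 391--407.

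\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{SZ} P. Sternberg, K. Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Rational Mech. Anal. 141 (1998), 375--400.

\bibitem{T} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984), 126--150.

\end{thebibliography}

\end{document}
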